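\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tcolorbox}
\usepackage{hyperref}
\usepackage{cleveref}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\clamp}{clamp}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\rt}{\mathrm{root}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\crefname{claim}{Claim}{Claims}
\newenvironment{tbox}{\begin{tcolorbox}[arc=0pt,boxrule=1pt,colback=white]}{\end{tcolorbox}}

\title{Distributed Paging on Arbitrary Networks Without Extra Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In distributed paging, $n$ processors with a total of $m$ memory slots serve reads and writes to shared files. Files may be replicated, moved and dropped, provided that one copy of each survives, and the goal is to minimize communication. Polylogarithmic competitive ratios have been known since the 1990s in two settings: when all distances are equal, and when the online algorithm has a polylogarithmic factor more memory than the optimum.

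We show that neither assumption is needed. On every network, and for every file size:
\begin{itemize}
\item There is a randomized $O(\log^2 n\log m)$-competitive algorithm that uses \emph{no} extra memory. The dependence on $m$ is optimal.
\item If all processors have the same capacity, then $1+\epsilon$ times that capacity suffices for a ratio of $O(\log^2 n\log(n/\epsilon))$.
\end{itemize}
Neither bound depends on the diameter of the network. The proof resembles an analysis of set-associative caches: we split the memory into separately managed caches, and compare all of them with one reference that is independent of their hash function.
\end{abstract}

\section{Introduction}

In the \defn{distributed paging} problem~\cite{BFR,HeatDump}, a collection of files lives in the memories of a network of processors. A processor reads a file by contacting the nearest copy, and writes a file by updating every copy. An online algorithm decides where the copies are kept.

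Replication makes reads cheaper, but it makes writes more expensive and it uses up memory. Moreover, there is no backing store. A processor that evicts the last copy of a file must send it to another processor, which may have to evict something in turn. An algorithm must therefore decide both which files each region of the network should hold and which regions should have spare room. This raises the question: \textit{is there a polylogarithmically competitive algorithm that works on every network, using only the memory that the optimum has?}

The question dates back to the work that introduced the problem in the early 1990s; see the survey~\cite{Survey}. Awerbuch, Bartal and Fiat answered it for uniform networks, in which all distances are equal~\cite{HeatDump}. They later obtained a polylogarithmic ratio on general networks, by enlarging the memories by a factor polylogarithmic in the size and diameter of the network~\cite{General}. To the best of our knowledge, the question has remained open on general networks, even with a constant factor of extra memory.

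\subsection{This paper}

We answer the question affirmatively. Let $n$ be the number of processors and let $m$ be their total capacity.

\paragraph*{Competitive analysis without extra memory}
We give a randomized algorithm that is $O(\log^2 n\log m)$-competitive against an oblivious adversary (\Cref{thm:main}). It handles arbitrary distances, arbitrary capacities, and both reads and writes. A factor $\Omega(\log m)$ is unavoidable already for $n=2$, by the lower bound for randomized paging~\cite{Marking}. Our results concern the competitive ratio, and we make no claim about running time.

\paragraph*{Competitive analysis with a little extra memory}
When the capacities are equal, $(1+\epsilon)$-resource augmentation makes the ratio $O(\log^2 n\log(n/\epsilon))$, however large the memories are (\Cref{thm:aug}).

\paragraph*{Set-associative caches and networks}
One step of our proof parallels the analysis of set-associative caches by Bender, Das, Farach-Colton and Tagliavini~\cite{BDFT}. They study many small caches that run separately, and compare them with a single reference cache that never sees the hash function. The small caches lose to the reference only through \defn{bad evictions}, which are evictions of items that the reference still holds. These are rare because the contents of the reference are a fixed set, on which the hash values are fresh.

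That step uses their notion of bad evictions against a hash-independent reference, though none of their theorems, and three things differ. First, the small caches are not given, and we show how to extract them from a network. Second, their capacities vary over time, and must be exchanged without creating memory. Third, the hash function ranks the items within a cache instead of assigning items to caches. Our reference is fractional, and the hash function steers bad evictions toward the items that the reference has already partly given up. As a result, neither extra memory nor rehashing is required.

\subsection{Organization}

\Cref{sec:related} discusses earlier work and \Cref{sec:prelim} fixes the model. \Cref{sec:main} reduces the main theorem to a problem about a tree of caches, which \Cref{sec:tree} solves. \Cref{sec:aug} treats resource augmentation.

\section{Related work}
\label{sec:related}

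Bartal, Fiat and Rabani~\cite{BFR} introduced distributed paging under the name \textit{constrained file allocation}, and showed that its deterministic ratio on uniform networks is $\Theta(m)$. The randomized algorithm of~\cite{HeatDump} is $O(\log m)$-competitive on those networks. When memory is unlimited, the files do not interact, and the ratio on general networks is $\Theta(\log n)$~\cite{BFR,FileAlloc}.

Work on non-uniform networks has relied on resource augmentation. Besides~\cite{General}, this includes the \textit{hierarchical cooperative caching} of Li, Plaxton, Tiwari and Venkataramani~\cite{LPTV}, which concerns read-only files in an ultrametric. They show that the augmentation needed for a constant ratio is proportional to the depth of the hierarchy. Augmentation of that order lets each level have memory of its own. In our setting all levels must share the same slots.

Moving spare slots around a network resembles the $k$-server problem, for which polylogarithmic ratios are known~\cite{BBMN,BCLLM}. We know of no reduction from distributed paging to it, since a slot's value depends on the file it holds and on where the other copies are. We do borrow two devices from that literature. \Cref{lem:round} is a version of the balanced rounding of Bansal, Buchbinder, M\k{a}dry and Naor~\cite{BBMN}, and the map $g$ in \Cref{lem:cap} comes from Bubeck, Cohen, Lee, Lee and M\k{a}dry~\cite{BCLLM}.

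Our reference is computed by entropic projections with multiplicative slack. This follows the algorithm of Bhattacharya, Buchbinder, Levin and Saranurak for chasing packing-covering bodies~\cite{BBLS}. Ranking items by scaled exponential variables is standard in weighted sampling~\cite{CK}. Tree embeddings were applied to distributed paging by Bartal~\cite{Bartal}, and handling large files by sampling requests is standard in file allocation~\cite{BFR}. The main new ingredients are the reduction of \Cref{sec:main} and the rule for dividing capacity in \Cref{sub:cap}.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Distributed paging}
The network is a metric space $(V,d)$ on $n\ge2$ processors. Processor $v$ has $k_v\ge1$ slots, and $m:=\sum_v k_v$. There are $F\le m$ files, each occupying one slot. A \defn{configuration} gives every file $p$ a nonempty set $Q(p)\subseteq V$ of locations, with at most $k_v$ files at each $v$.

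A request $(v,p)$ is a read or a write. A read costs $d(v,Q(p))$. A write costs the length of a shortest tree connecting $Q(p)\cup\{v\}$. Between requests, and before the first, the algorithm may change its configuration from $Q$ to any $Q'$. For each file $p$ it then pays $D$ times the length of a shortest forest that connects every processor of $Q'(p)$ to some processor of $Q(p)$. Here $D\ge1$ is the \defn{file size}. We call this payment the \defn{transfer cost}. Dropping a copy is free.

\paragraph{Competitive analysis}
The request sequence is fixed before the algorithm makes its random choices. An algorithm is \defn{$c$-competitive} if its expected cost is at most $c\cdot\OPT+\kappa$, where $\OPT$ is the optimal offline cost. Throughout, $\kappa$ denotes a quantity that does not depend on the request sequence, and it may change from line to line. With \defn{$\rho$-resource augmentation}, the online algorithm has $\lfloor\rho k_v\rfloor$ slots at $v$. Our algorithms initialize themselves in a step $0$ that has no request, whose cost is part of $\kappa$.

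\paragraph{Trees}
A \defn{hierarchy} is a rooted tree with leaf set $V$ in which every internal node $T$ has at least two children and a label $\ell(T)>0$. Labels decrease by a factor of at least $16$ from parent to child. The distance between two leaves is the label of their lowest common ancestor. We use the following theorem, with labels rounded up to powers of $16$.

\begin{theorem}[\cite{FRT}]
\label{thm:frt}
For every $n$-point metric there is a finitely supported distribution on hierarchies under which no distance ever shrinks, and every distance grows by a factor $O(\log n)$ in expectation.
\end{theorem}

We write $k(C)$ for the total capacity of the processors under a node $C$. A child $C$ of $T$ has \defn{weight} $w(C):=\ell(T)$. A directed edge $(u,v)$ between processors \defn{enters} $C$ if $v$ is under $C$ and $u$ is not. Since weights decrease geometrically,
\begin{equation}
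\label{eq:enter}
\text{the nodes entered by an edge have total weight at most twice its length.}
\end{equation}

\paragraph{Tail means}
Let $X$ be a random variable with values in $\{0,\dots,m\}$, and let $c\ge1$. Define $\lo_c(X)$ and $\hi_c(X)$ as the minimum and maximum of $\E[\omega X]$ over random variables $\omega\in[0,c]$ with $\E\omega=1$. These quantities are also known as conditional values at risk~\cite{RU}. The interval $[\lo_c(X),\hi_c(X)]$ contains $\E X$ and grows with $c$. Writing $x_+:=\max\{x,0\}$, the definition gives, for every real $J$,
\begin{gather}
\lo_c(X+Y)\ge\lo_c(X)+\lo_c(Y),\qquad \hi_c(X+Y)\le\hi_c(X)+\hi_c(Y),\label{eq:add}\\
J-\lo_c(X)\le c\,\E(J-X)_+,\qquad \hi_c(X)-J\le c\,\E(X-J)_+.\label{eq:short}
\end{gather}
The extremes are attained by concentrating $\omega$ on the smallest or the largest values of $X$. Hence
\begin{equation}
\label{eq:formula}
\lo_c(X)=\sum_{j=1}^m\bigl(1-c\Pr[X<j]\bigr)_+,\qquad
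\hi_c(X)=\sum_{j=1}^m\min\{1,\,c\Pr[X\ge j]\}.
\end{equation}

Finally, $\clamp(x;a,b)$ is the point of $[a,b]$ nearest to $x$, and $\Delta$ denotes the change of a quantity during one step.

\section{Distributed Paging Does Not Need Extra Memory}
\label{sec:main}

This section proves our main result, assuming one theorem that is established in \Cref{sec:tree}.

\begin{theorem}
\label{thm:main}
For every network, all capacities and every file size, distributed paging has a randomized $O(\log^2 n\log m)$-competitive algorithm without resource augmentation.
\end{theorem}

\subsection{Proof Outline}

It is enough to treat a hierarchy with $D=1$. Suppose the subtree of $T$ holds $z_T$ distinct files. Then $\sum_C z_C-z_T$, with the sum over the children of $T$, counts the duplicates among those children. We view $z_T$ as the capacity of a cache of files, and the number of duplicates as the capacity of a second cache. The identity above is then a conservation law for capacities. We show that it is the \emph{only} interaction that matters: up to constant factors, the contents of these caches may be chosen separately.

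To choose them, we maintain a deterministic reference, which is a slowly changing approximation to a distribution over the states of all the caches. Each capacity is kept, up to a small error, between two tail means of its distribution. By \eqref{eq:add}, this is compatible with the conservation law. By \eqref{eq:short}, a cache then has little overflow on any set of items that the reference almost fully holds. A hash function picks the items that overflow, and we charge these bad evictions to changes in the reference.

\subsection{Cache Trees}

Fix a hierarchy. Give every internal node $T$ an additional leaf child $T^\circ$ of weight $w(T^\circ):=\ell(T)$. The resulting \defn{extended tree} has at most $2n-1$ leaves. A vector indexed by its nodes is \defn{additive} if the entry of each internal node is the sum of the entries of its children. We put $\|x\|:=\sum_{e\ne\rt}w(e)|x_e|$.

For each internal node $T$ and file $p$, one child of $T$ in the hierarchy is \defn{preferred}. It is the child under which $p$ was most recently requested, and is arbitrary before the first such request. Every other child of $T$ in the hierarchy carries one \defn{token} of $(T,p)$. When the preference switches from $C_1$ to $C_2$, the token on $C_2$ moves to $C_1$ and keeps its identity. Thus tokens move in a way that depends only on the requests. Informally, a token is a permit to keep a duplicate.

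A \defn{state} of the cache tree consists of:
\begin{itemize}
\item an additive vector $s$ of nonnegative integers with $s_\rt=m-F$;
\item for each non-root node $C$ of the hierarchy, a \defn{file cache} $A_C$ of weight $w(C)$ and capacity $k(C)-s_C$, whose items are files;
\item for each internal node $T$, a \defn{token cache} $B_T$ of weight $\ell(T)$ and capacity $s_{T^\circ}$, whose items are the tokens of the pairs $(T,p)$.
\end{itemize}
No cache may exceed its capacity. Each cache has at most $nm$ possible items.

In the \defn{cache-tree problem}, a request $(v,p)$ accesses $p$ in $A_C$ for every non-root $C$ on the path from the root to $v$. It also accesses each token that it moves. If it is a write, then all tokens of $p$, at all nodes, are \defn{banned} for this step. The algorithm sees the request and chooses a state that caches no banned token. It pays $\|\Delta s\|$, plus the weight of the cache for every insertion, every eviction and every \defn{miss}. A miss is an accessed item that is absent from the new state.

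\begin{theorem}
\label{thm:tree}
The cache-tree problem has a randomized $O(\log n\log m)$-competitive algorithm.
\end{theorem}

\subsection{Auxiliary Results}

The next two lemmas show that, on a hierarchy with $D=1$, the two problems are equivalent up to constant factors.

\begin{lemma}
\label{lem:to}
A distributed paging solution of cost $G$ yields a cache-tree solution of cost $O(G)+\kappa$.
\end{lemma}
\begin{proof}
For each step, consider the configuration in which the request is served. Let $A_C$ be the set of files with a copy under $C$, and set
\[
s_C:=k(C)-|A_C|,\qquad s_{T^\circ}:=\sum_{C\text{ child of }T}|A_C|-|A_T|.
\]
This vector is additive and nonnegative, with $s_\rt=m-F$.

Orient each transfer forest away from the old copies. A file joins $A_C$ only if an edge of its forest enters $C$. By \eqref{eq:enter}, insertions into file caches cost at most $2G$. Evictions outnumber insertions by at most $\kappa$, and the changes of $s$ cost at most a constant times the changes of the file caches. If $(v,p)$ misses in $A_C$, then the route from a copy of $p$ to $v$ enters $C$, so these misses cost at most $2G$. Similarly, orienting the tree of a write $(v,p)$ away from $v$ shows that
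\begin{equation}
\label{eq:write}
\sum\{w(C): p\in A_C,\ v\text{ is not under }C\}\le 2\cdot(\text{cost of the write}).
\end{equation}

It remains to fill the token caches. Fix $T$ and $p$, and let $H$ be the set of children $C$ of $T$ with $p\in A_C$. If $H\neq\emptyset$, omit one of its members: the preferred child if it is in $H$, and otherwise the first in some fixed order. Cache the tokens on the other members, except in steps in which they are banned. This uses at most $(|H|-1)_+$ slots, and these numbers sum over $p$ to $s_{T^\circ}$.

Obeying a ban and then restoring the tokens takes at most $2(|H|-1)_+$ changes, which \eqref{eq:write} pays for. Apart from bans, think of a step as first updating $H$ and then updating the preference. Adding or removing one member of $H$ changes $O(1)$ cached tokens, and we charge them to the corresponding change of $A_C$.

Now consider a switch from $C_1$ to $C_2$. If it is a read and $C_1,C_2\in H$, then the set of cached tokens does not change, and the accessed token is in it. Any other switch causes $O(1)$ changes and at most one miss. We charge it as follows.
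\begin{itemize}
\item If $C_2\notin H$, we charge the current miss in $A_{C_2}$.
\item If $C_1\notin H$, consider the previous request for $p$ under $T$, which came from under $C_1$. Either it missed in $A_{C_1}$, or $p$ has left $A_{C_1}$ since then, and we charge that event. If there is no previous request, the cost goes into $\kappa$.
\item Otherwise the request is a write and $C_1\in H$. We charge the term $w(C_1)$ in \eqref{eq:write}.
\end{itemize}
Each event is charged $O(1)$ times its weight.
\end{proof}

\begin{lemma}
\label{lem:from}
A cache-tree solution of cost $G$ can be converted online into a distributed paging solution of cost $O(G)+\kappa$.
\end{lemma}
\begin{proof}
After serving a request, we obtain the new state of the cache tree. We then assign to each node $C$ of the hierarchy a set $Z_C$ of at most $k(C)-s_C$ files, and each processor $v$ stores $Z_v$.

\begin{tbox}
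\textbf{Algorithm:} Placing the files

Let $Z_\rt$ contain all files. For each internal node $T$, from the top down:
\begin{itemize}
\item A file $p\in A_C$ is \defn{reserved} at the child $C$ if either
\begin{itemize}
\item[(a)] $C$ is preferred and $p\in Z_T$; or
\item[(b)] $C$ carries a token of $(T,p)$ that is in $B_T$, and $p$ was reserved at $C$ in the previous step.
\end{itemize}
\item The files of $Z_T$ that are reserved at no child are \defn{floating}. Assign each to one child. Files that were already floating keep their child as far as room permits, and the rest go to any children with room.
\item Let $Z_C$ consist of the files reserved at $C$ and the floating files assigned to $C$.
\end{itemize}
\end{tbox}

The reserved files fit in $Z_C$ because they belong to $A_C$. The floating files fit as well, because the total number of places needed is at most
\[
|Z_T|+|B_T|\le k(T)-s_T+s_{T^\circ}=\sum_C\bigl(k(C)-s_C\bigr).
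\]
Every file of $Z_T$ belongs to the set of some child, and hence has a copy under $T$. In particular, we obtain a configuration. Note also that a file can join $Z_C$ only while it is in $Z_T$.

Let $I_C$ be the total number of insertions into $Z_C$ after step $0$. The number of removals is at most $I_C+\kappa$. We will also use the following observation. If, after a request $(v,p)$, some node on the path to $v$ lacks $p$ in its set, then the highest such node $C^*$ had a miss in $A_{C^*}$, by rule (a).

\begin{claim}
\label{clm:ins}
We have $\sum_C w(C)I_C\le O(G)+\kappa$.
\end{claim}
\begin{proof}
Fix an internal node $T$. Let $N_T$ count the insertions, evictions and misses in $B_T$ and in the file caches of the children $C$ of $T$, together with the unit changes of their entries $s_C$. Then $\sum_T\ell(T)N_T\le G$. Let $M_T$ count the requests $(v,p)$ with $v$ under $T$ after which $p\notin Z_T$. The nodes that count a given request lie on a path descending from $C^*$, so their labels sum to at most $w(C^*)$. Hence $\sum_T\ell(T)M_T\le G$.

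Call $p$ \emph{eligible} at $C$ if $p\in A_C$, and $C$ is preferred or carries a cached token of $(T,p)$. Eligibility can begin in three ways: $p$ is inserted into $A_C$; the token on $C$ is inserted into $B_T$; or $C$ becomes preferred when its token was not cached. In the last case the token is accessed, so it is inserted or missed. Thus eligibility begins, and therefore ends, at most $N_T+\kappa$ times.

A reservation ends while the file stays eligible only if $C$ is preferred and $p\notin Z_T$. If $C$ was already preferred, then $p$ has just left $Z_T$. If not, the request is counted by $M_T$. So reservations at the children of $T$ end, and therefore begin, at most $R:=N_T+I_T+M_T+\kappa$ times.

A floating file is given a new child only when it joins $Z_T$, loses a reservation, or is displaced by a new reservation or a decrease in capacity. This happens at most $I_T+2R+N_T$ times. Adding the new reservations,
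\[
\sum_{C\text{ child of }T}I_C\le 4I_T+4N_T+3M_T+\kappa.
\]
Multiply by $\ell(T)$ and sum over $T$. Since $I_\rt=0$, and $4\ell(T)\le w(T)/4$ for every other $T$, the terms in $I_T$ are absorbed by the left side.
\end{proof}

\emph{Transfers.} Fix a step and a file $p$. Represent each node whose old set contained $p$ by an old copy under it. Represent each node whose set gains $p$ by a processor under it that stores $p$ after the step. For each node $C$ of the second kind, join its representative to that of its parent by an edge of length at most $w(C)$. This connects all new copies to old ones. The total transfer cost is thus at most $\sum_Cw(C)I_C$.

\emph{Reads.} After the step there is a copy within distance $w(C^*)$ of $v$, or at $v$ if $C^*$ does not exist. So the read, which was served before the step, cost at most the miss cost plus the transfer cost of the step.

\emph{Writes.} In a step that writes $p$, rule (b) does not apply to $p$. Afterwards, the nodes whose sets contain $p$ form a single path from the root to a processor $u$, and $d(u,v)$ is at most the miss cost of the step. Let $\mathcal C$ be the set of nodes off this path that had a copy of $p$ under them before the step. Represent each of them by such a copy, and represent the nodes on the path by $u$. Joining representatives as above shows that the write cost at most $d(u,v)+\sum_{C\in\mathcal C}w(C)$.

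Right after the previous write of $p$, or after step $0$ if there is none, the nodes whose sets contained $p$ also formed a path from the root. Moreover, $p$ can reach the sets in a new subtree only through the top node of that subtree. So each $C\in\mathcal C$ has had $p\in Z_C$ at some time from then on, and has since lost it. We charge $w(C)$ to that removal. No removal is charged twice, and \Cref{clm:ins} finishes the proof.
\end{proof}

\subsection{Proof of \Cref{thm:main}}

First let $D=1$. Draw a hierarchy from \Cref{thm:frt}. The cost of the optimal solution is a sum of distances, so its expected cost in the hierarchy is $O(\log n)\OPT$. By \Cref{lem:to}, \Cref{thm:tree} and \Cref{lem:from}, we obtain an online solution whose expected cost in the hierarchy is $O(\log^2n\log m)\OPT+\kappa$. Its cost in the network is no larger.

For general $D$, pass each request to this algorithm independently with probability $1/D$, and copy its configuration. The configuration that serves a request is independent of whether that request is sampled. Hence our expected service cost is $D$ times that of the simulated algorithm. The same holds for the transfer cost. Conversely, the optimal solution serves the sample with file size $1$ at expected cost $\OPT/D$. The ratio is therefore preserved. \qed

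\section{Hashed Caches Can Follow a Common Reference}
\label{sec:tree}

We now prove \Cref{thm:tree}. In this section $\OPT$ is the optimal cost of the cache-tree problem. Set
\[
\gamma:=\frac1{2(2+\log_2n)},\qquad \beta:=\frac1{4n},\qquad \theta:=\frac{\beta}{9nm}.
\]

\subsection{The Reference}

Encode a state by a $0/1$ vector with the following weighted coordinates. For every non-root node $e$ of the extended tree and every $j\in\{1,\dots,m\}$, include the indicators of $s_e<j$ and of $s_e\ge j$, each with weight $w(e)$. For every cache and each of its possible items, include the indicator that the item is \emph{absent}, with the weight of the cache.

Write $w_i$ for the weight of coordinate $i$, and $\|y\|:=\sum_iw_i|y_i|$. The distance between two encodings is at most twice the cost of moving between the states. The miss cost of step $t$ is a linear function $\mu_t$ of the encoding. Let $P_t$ be the convex hull of the encodings of the states allowed in step $t$.

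\begin{lemma}
\label{lem:ref}
A deterministic online algorithm maintains a point $y\in P_t$ and a vector $r$ such that
\begin{equation}
\label{eq:track}
e^{-\gamma}(y_i+\theta)\le r_i\le e^{\gamma}(y_i+\theta)\quad\text{for all }i,
\end{equation}
and $\sum_t\bigl(\|\Delta r\|+\mu_t(y)\bigr)\le O(\gamma^{-1}\log\theta^{-1})\,\OPT+\kappa$.
\end{lemma}

Only $r$ is required to move slowly. The point $y$ may change arbitrarily.

\begin{proof}
Start with $r_i=1$. In step $t$, define for $a>0$
\[
r_i'(a):=\clamp(r_i;\,e^{-\gamma}a,\,e^{\gamma}a),
\]
and let $\phi_i$ be an antiderivative of $\ln(r'_i(a)/r_i)$. This derivative is continuous and nondecreasing, so $\phi_i$ is convex. Choose $y\in P_t$ to minimize $\mu_t(y)+\sum_iw_i\phi_i(y_i+\theta)$. With $a_i:=y_i+\theta$, replace $r_i$ by $r_i':=r_i'(a_i)$. Then \eqref{eq:track} holds. Since $r_i'$ lies between $r_i$ and $a_i$, all entries of $r$ stay in $[\theta,2]$.

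Let $y^*$ encode the state of the optimum, and consider the potential
\[
\Phi:=\sum_iw_i\bigl(r_i-(y_i^*+\theta)\ln r_i\bigr),
\]
which satisfies $|\Phi|\le\kappa$. Let the optimum move first. This raises $\Phi$ by at most $\ln(1/\theta)\|\Delta y^*\|$, and now $y^*\in P_t$. Put $\lambda_i:=\ln(r_i'/r_i)$. The optimality of $y$ gives
\[
\mu_t(y^*)-\mu_t(y)+\sum_iw_i\lambda_i(y_i^*-y_i)\ge0.
\]
So the update of $r$ changes $\Phi$ by at most
\[
\mu_t(y^*)-\mu_t(y)+\sum_iw_i\,(r_i'-r_i-a_i\lambda_i).
\]
We always have $r_i'\lambda_i\ge r_i'-r_i$. If $r_i'>r_i$ then $a_i=e^\gamma r_i'$, and if $r_i'<r_i$ then $a_i=e^{-\gamma}r_i'$. In both cases,
\[
r_i'-r_i-a_i\lambda_i\le-(1-e^{-\gamma})|r_i'-r_i|\le-\tfrac\gamma2|r_i'-r_i|.
\]
Summing over the steps yields
\[
\sum_t\Bigl(\tfrac\gamma2\|\Delta r\|+\mu_t(y)\Bigr)\le\sum_t\bigl(\mu_t(y^*)+\ln(1/\theta)\|\Delta y^*\|\bigr)+\kappa.\qedhere
\]
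\end{proof}

For a coordinate $i$ that belongs to an item of a cache, define the \defn{rate} $q_i:=(e^{-\gamma}r_i-\theta)_+$. It measures how far the reference has given up the item. By \eqref{eq:track} and $e^{2\gamma}\le2$,
\begin{equation}
\label{eq:rate}
q_i\le y_i\le2(q_i+\theta),\qquad|\Delta q_i|\le|\Delta r_i|.
\end{equation}
We write $q(S):=\sum_{i\in S}q_i$.

\subsection{Dividing the Capacity}
\label{sub:cap}

We first choose fractional capacities under which every set of items of small total rate nearly fits.

\begin{lemma}
\label{lem:cap}
A deterministic online algorithm maintains a nonnegative additive real vector $\bar s$ with $\bar s_\rt=m-F$ and $\|\Delta\bar s\|=O(\|\Delta r\|)$, such that the following holds. If $\bar s$ gives a cache the capacity $\bar z$, then every set $S$ of possible items of that cache satisfies
\begin{equation}
\label{eq:fit}
(|S|-\bar z)_+\le12\,q(S).
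\end{equation}
\end{lemma}
\begin{proof}
The point $y$ is the expected encoding of some random state. Let $X_e$ be the entry $s_e$ of that state. The random vector $X$ is additive.

At each internal node of the extended tree, call one child with the most leaves under it \emph{heavy}, and the others \emph{light}. The \emph{rank} of a node is one plus the number of light nodes on its path from the root, itself included. Ranks are at most $2+\log_2n$. Put $c_a:=e^{2\gamma a}$, so that $c_a\le3$ for every rank $a$, and put $\eta:=3m\theta$.

In \eqref{eq:formula}, take $X=X_e$ and $c=c_a$, and replace each probability $y_i$ by $e^\gamma r_i$. Call the resulting numbers $L_e^a$ and $U_e^a$. They depend only on $r$. We have $y_i\le e^\gamma r_i\le e^{2\gamma}(y_i+\theta)$. Thus, whenever $c_{a+1}\le3$,
\begin{equation}
\label{eq:sandwich}
\lo_{c_{a+1}}(X_e)-\eta\le L_e^a\le\lo_{c_a}(X_e)\le\hi_{c_a}(X_e)\le U_e^a\le\hi_{c_{a+1}}(X_e)+\eta.
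\end{equation}

We define an additive vector $f$ from the top down, starting with $f_\rt:=m-F$. Let $T$ have rank $a$ and heavy child $H$. With sums taken over the light children $e$ of $T$, set
\[
\Lambda:=\clamp\Bigl(f_T-L_H^0;\ \sum_eL_e^a,\ \sum_eU_e^a\Bigr),\qquad
f_H:=f_T-\Lambda,\qquad f_e:=\clamp(\xi;L_e^a,U_e^a),
\]
where the real number $\xi$ is chosen so that $\sum_ef_e=\Lambda$.

\begin{claim}
\label{clm:interval}
Every node $e$ of rank $a$ has $f_e\in[\lo_{c_a}(X_e)-\eta,\ \hi_{c_a}(X_e)+\eta]$.
\end{claim}
\begin{proof}
This holds at the root, where $X_e=m-F$. For light nodes it follows from \eqref{eq:sandwich}. Suppose it holds for $T$, and consider the heavy child $H$, which has the same rank $a\ge1$. By \eqref{eq:sandwich}, $L_H^0$ lies in the interval required of $f_H$, so we are done if $f_H=L_H^0$. If $f_H<L_H^0$, only the lower bound is in question. In that case $\Lambda=\sum_eL_e^a$, and by \eqref{eq:add},
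\[
f_H\ge\lo_{c_a}(X_T)-\eta-\sum_e\lo_{c_a}(X_e)\ge\lo_{c_a}(X_H)-\eta.
\]
If $f_H>L_H^0$, then $\Lambda=\sum_eU_e^a$, and the upper bound follows in the same way.
\end{proof}

\begin{claim}
\label{clm:move}
We have $\|\Delta f\|=O(\|\Delta r\|)$.
\end{claim}
\begin{proof}
Let $\delta_T:=|\Delta L_H^0|+\sum_e(|\Delta L_e^a|+|\Delta U_e^a|)$. Then $\sum_T\ell(T)\delta_T\le3\|\Delta r\|$. We have $|\Delta\Lambda|\le|\Delta f_T|+\delta_T$ and $|\Delta f_H|\le2|\Delta f_T|+\delta_T$.

Updating the intervals with $\xi$ fixed moves the light entries by at most $\delta_T$ in total. Updating $\xi$ then moves them all in one direction, by at most $|\Delta\Lambda|+\delta_T$ in total. Altogether the children of $T$ move by at most $3|\Delta f_T|+4\delta_T$. Multiply by $\ell(T)$ and sum over $T$, using $\Delta f_\rt=0$ and $\ell(T)\le w(T)/16$ for the other nodes.
\end{proof}

It remains to remove the additive errors, which would accumulate over a long sequence. Let $g(x):=x-\dist(x,\mathbb Z)$. This function is nondecreasing, $2$-Lipschitz and superadditive. It equals $J$ on $[J,J+\frac12]$ for every integer $J$, and so
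\begin{equation}
\label{eq:g}
J-g(x)\le2(J-x)_+,\qquad g(x)-J\le2\bigl(x-J-\tfrac12\bigr)_+.
\end{equation}
Let $n_e$ be the number of leaves of the extended tree under $e$, so that $\beta\le\beta n_e\le\frac12-\beta$. The vector $x_e:=f_e+\beta n_e$ is additive. It is nonnegative because $f_e\ge-\eta\ge-\beta$. Set
\[
\bar s_C:=g(x_C)\ \text{ for nodes $C$ of the hierarchy},\qquad
\bar s_{T^\circ}:=\bar s_T-\sum_{C\text{ child of }T}\bar s_C,
\]
where the sum is over the children in the hierarchy. Superadditivity gives $\bar s_{T^\circ}\ge g(x_{T^\circ})$. Hence $\bar s$ is nonnegative and additive, with $\bar s_\rt=m-F$. By \Cref{clm:move}, $\|\Delta\bar s\|=O(\|\Delta r\|)$.

Fix a cache, and let $z^f$ and $z^X$ be the capacities given to it by $f$ and by $X$. Apply the first inequality of \eqref{eq:g} with $J=|S|$ if it is a token cache, and the second with $J=k(C)-|S|$ if it is $A_C$. Either way,
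\begin{equation}
\label{eq:margin}
(|S|-\bar z)_+\le2\,(|S|-z^f-\beta)_+.
\end{equation}
The random state omits at least $|S|-z^X$ items of $S$. Therefore,
\begin{align*}
|S|-z^f&\le3\,\E(|S|-z^X)_++\eta&&\text{(by \Cref{clm:interval} and \eqref{eq:short})}\\
&\le3\sum_{i\in S}y_i+\eta\\
&\le6q(S)+6nm\theta+3m\theta&&\text{(by \eqref{eq:rate})}\\
&\le6q(S)+\beta.
\end{align*}
Together with \eqref{eq:margin}, this proves \eqref{eq:fit}.
\end{proof}

Taking $S=\emptyset$ in \eqref{eq:fit} shows that all capacities are nonnegative. The next lemma makes them integral. Its proof appears in \Cref{sub:missing}.

\begin{lemma}
\label{lem:round}
Let $\bar s$ be an additive real vector that changes online and has a fixed integer at the root. One can maintain a random additive integer vector $s$ such that, in every step, $\E s=\bar s$, each $s_e$ lies in $\{\lfloor\bar s_e\rfloor,\lceil\bar s_e\rceil\}$, and $\E\|\Delta s\|\le11\|\Delta\bar s\|$.
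\end{lemma}

Let $z$ be the resulting integer capacity of a cache. The function $z\mapsto(|S|-z)_+$ is linear between consecutive integers. So \eqref{eq:fit} gives, for every fixed set $S$,
\begin{equation}
\label{eq:overflow}
\E(|S|-z)_+\le12q(S),\qquad\text{and always}\qquad(|S|-z)_+\le12q(S)+1.
\end{equation}

\subsection{Counting Bad Evictions}

Each cache now runs separately, using only its own rates and its own capacity.

\begin{tbox}
\textbf{Algorithm:} A hashed cache with rates $q$ and capacity $z$
\begin{itemize}
\item Draw once a hash function $h$ that gives the items independent exponential values of mean $1$, independently of all other random choices.
\item Maintain a \defn{reference cache} $S$, initially empty. An item joins $S$ when $q_i\le1/48$ and leaves it when $q_i>1/24$.
\item Store the $\min\{z,|S|\}$ items of $S$ with the largest \defn{priority} $h(i)/q_i$. Rate $0$ means infinite priority, and ties are broken in a fixed order.
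\end{itemize}
\end{tbox}

A banned token has $y_i=1$, so $q_i>1/24$ by \eqref{eq:rate}, and it is not stored. The caches and the vector $s$ therefore form an allowed state.

As in~\cite{BDFT}, an eviction is bad if the item is in the reference cache after the step. The essential point is that $q$, $S$ and $z$, over all steps, are independent of $h$.

\begin{lemma}
\label{lem:hash}
In every step, item $i$ is absent from the cache with probability at most $48q_i$. In a step that changes $(S,q,z)$ to $(S',q',z')$, the expected number of bad evictions is at most
\[
|S'\setminus S|+\E|z'-z|+24\sum_i|q_i'-q_i|.
\]
\end{lemma}
\begin{proof}
View the priority of an item as the time at which an exponential clock of rate $q_i$ rings. The items of $S$ that are left out are those whose clocks ring first.

\begin{claim}
\label{clm:race}
Consider independent clocks with rates $\tilde q_i\le1/24$ that sum to $R$. Let $b\ge0$ be a random integer, independent of the clocks, with $\E b\le12R$ and $b\le12R+1$. Then clock $i$ is among the first $b$ to ring with probability at most $24\tilde q_i$. The time of the $b$-th ring, taken as $0$ if $b=0$, has expectation at most $24$.
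\end{claim}
\begin{proof}
If $R=0$, then $b=0$. Otherwise, condition on $b$. Before each of the first $b$ rings, the remaining clocks have total rate at least $R-(b-1)/24\ge R/2$. So that ring belongs to $i$ with probability at most $2\tilde q_i/R$, and its expected waiting time is at most $2/R$. Sum over the $b$ rings and take the expectation over $b$.
\end{proof}

If $i\notin S$, then $48q_i>1$. If $i\in S$, apply \Cref{clm:race} to $S$ with $b=(|S|-z)_+$, using \eqref{eq:overflow}. This proves the first statement.

For the second, put $S^*:=S\cap S'$, $z^*:=\max\{z,z'\}$ and $q_i^*:=\max\{q_i,q_i'\}$. We pass from the old contents to the new ones in four stages:
\[
(S,q,z)\to(S^*,q,z^*)\to(S^*,q^*,z^*)\to(S^*,q',z^*)\to(S',q',z').
\]
The first stage evicts only items outside $S'$. The last evicts at most one item for each item added and each unit of capacity lost, which is at most $|S'\setminus S|+|z'-z|$ in total.

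In the second stage, raise the rates one at a time. Let $b:=(|S^*|-z^*)_+$. By \eqref{eq:overflow} for $S^*$ at the old step, the hypotheses of \Cref{clm:race} hold throughout the stage. Raising the rate of $i$ from $a$ to $a+\delta$ can evict only $i$. Let $\tau$ be the time of the $b$-th ring among the other clocks. If $\tau=\infty$, then $i$ was already left out. Otherwise, given $\tau$, it is evicted with probability
\[
e^{-a\tau}-e^{-(a+\delta)\tau}\le\delta\,\tau e^{-a\tau}.
\]
Here $e^{-a\tau}$ is the probability that clock $i$, at rate $a$, rings after $\tau$. On that event $\tau$ is also the time of the $b$-th ring among all the clocks. So \Cref{clm:race} gives $\E[\tau e^{-a\tau};\,\tau<\infty]\le24$. The stage thus evicts at most $24\sum_i(q_i^*-q_i)$ items in expectation.

The third stage, run backwards, has the same form, now using \eqref{eq:overflow} at the new step. It keeps the number of stored items fixed, so it evicts equally many items in either direction. It contributes at most $24\sum_i(q_i^*-q_i')$, and the lemma follows.
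\end{proof}

\subsection{Proof of \Cref{thm:tree}}

By \Cref{lem:cap,lem:round}, the expected cost of changing $s$ is $O(\sum_t\|\Delta r\|)$. By \Cref{lem:hash} and \eqref{eq:rate}, the expected miss cost is at most $48\sum_t\mu_t(y)$.

Between two consecutive changes in an item's membership in $S$, its rate moves by at least $1/48$. So the changes of all the reference caches have total weight $O(\sum_t\|\Delta r\|)+\kappa$. Every eviction either accompanies such a change or is bad. By \Cref{lem:hash}, the bad evictions have expected total weight $O(\sum_t\|\Delta r\|)+\kappa$. Finally, insertions outnumber evictions by at most $\kappa$.

By \Cref{lem:ref}, the expected total cost is $O(\gamma^{-1}\log\theta^{-1})\OPT+\kappa$. Since $n\le m$, the ratio is $O(\log n\log m)$. \qed

\subsection{Missing Proof}
\label{sub:missing}

\begin{proof}[Proof of \Cref{lem:round}]
Call a random additive integer vector a \emph{rounding} of $x$ if its mean is $x$ and its entries are floors or ceilings of the entries of $x$. Every additive $x$ has a rounding. Indeed, list the leaves in depth-first order, and let $a_e$ and $b_e$ be the prefix sums of $x$ just before and just after the leaves under $e$. Then take $\lfloor b_e+u\rfloor-\lfloor a_e+u\rfloor$, for a single uniform $u\in[0,1)$.

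Suppose $s$ is a rounding of $\bar s$, and $\bar s$ changes to $\bar s'$. Let $\delta:=\|\bar s'-\bar s\|$ and $J_e:=[\lfloor\bar s_e'\rfloor,\lceil\bar s_e'\rceil]$. For a random vector $s'$, define
\[
\Psi(s'):=\sum_{e\ne\rt}w(e)\,\E\dist(s_e',J_e).
\]
Consider all couplings of $s$ with a random additive integer vector $s'$ that has mean $\bar s'$, has the given root entry, and lies in a sufficiently large box. They form a compact set. Choose one that minimizes $\E\|s'-s\|+5\Psi(s')$.

One candidate is $s+Y$, where $Y$ is an independent rounding of $\bar s'-\bar s$. No entry of $Y$ takes both signs, so $\E\|Y\|=\delta$. Also, $s_e$ is distributed as $\lfloor\bar s_e+u\rfloor$, while $\lfloor\bar s_e'+u\rfloor\in J_e$. This gives $\Psi(s)\le\delta$ and $\Psi(s+Y)\le2\delta$. The minimum is therefore at most $11\delta$.

We claim that the minimizer has $\Psi(s')=0$. If not, let $e$ be a highest node whose entry sometimes leaves $J_e$. Take outcomes $x$ and $x'$ of $s'$ with the largest and the smallest entry at $e$. The mean of this entry is $\bar s'_e$. Hence $x_e-x_e'\ge2$, and moving the two entries one unit toward each other lowers the sum of their distances to $J_e$ by at least $1$.

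The entries of $x$ and $x'$ at the parent of $e$ differ by at most $1$, so some sibling $e'$ has $x_{e'}<x'_{e'}$. By additivity, there is a path from $e$ down to a leaf on which $x>x'$, and a path from $e'$ down to a leaf on which $x<x'$. At every node of these two paths, decrease the larger entry by one and increase the smaller by one. This preserves additivity, the box and the sum $x+x'$. By convexity, it increases no node's contribution to $\Psi$.

Apply this change to a small probability mass $\zeta$ of each of the two outcomes. Then $5\Psi$ falls by at least $5\zeta w(e)$. Siblings have equal weight, so $\E\|s'-s\|$ rises by at most $4\cdot\frac{16}{15}\zeta w(e)$, which is less. This contradicts minimality.

Thus $s'$ is a rounding of $\bar s'$. The algorithm samples it from the coupling, conditioned on the current value of $s$.
\end{proof}

\section{A Little Extra Memory Removes the Dependence on the Capacity}
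\label{sec:aug}

The factor $\log m$ arises only because $\theta$ must be small enough to keep all additive errors below one slot. Extra memory can absorb much larger errors.

\begin{theorem}
\label{thm:aug}
Suppose every processor has capacity $k$, and let $\epsilon\in(0,1]$. On every network and for every file size, distributed paging has a randomized $O(\log^2n\log(n/\epsilon))$-competitive algorithm using $(1+\epsilon)$-resource augmentation.
\end{theorem}
\begin{proof}
If $\epsilon k<2$, then $m<2n/\epsilon$ and \Cref{thm:main} applies. Otherwise, set $\beta:=\lfloor\epsilon k/2\rfloor$ and $\theta:=\beta/(9nm)=\Theta(\epsilon/n^2)$. Compute the reference and the vector $f$ as before, for the original capacities. The online algorithm uses $k+2\beta$ slots per processor. It skips the map $g$ and takes $\bar s_e:=f_e+\beta n_e$, which is nonnegative and additive.

A node $C$ of the hierarchy with $\nu$ processors under it has $n_C\le2\nu-1$. So the capacity of $A_C$ is
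\[
k(C)+2\beta\nu-\bar s_C\ge k(C)-f_C+\beta.
\]
The capacity of $B_T$ is $f_{T^\circ}+\beta$. Hence \eqref{eq:margin} holds, and \eqref{eq:fit} follows as before.

The root entry of $\bar s$ is a fixed integer, as \Cref{lem:round} requires. It leaves room for at least $F$ files at the root, which is all that the proof of \Cref{lem:from} uses about that entry. The remaining arguments are unchanged, and the ratio is $O(\log n\cdot\gamma^{-1}\log\theta^{-1})$.
\end{proof}

\section{Conclusion}

How much extra memory does a network need in order to page its files with a polylogarithmic competitive ratio? None is needed. If the capacities are equal, an $\epsilon$ fraction is enough to make the ratio independent of them. The dependence on $m$ in \Cref{thm:main} is optimal, but we do not know the right dependence on $n$.

\end{document}
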